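\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}

\title{Zeros and strong asymptotics of complex orthogonal polynomials for arbitrary polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider polynomials $P_n$ that are orthogonal with respect to $e^{-nV}$ on a contour in the complex plane. By the theorem of Gonchar and Rakhmanov, their zeros converge weakly to the equilibrium measure of an $S$-curve. We prove a strong form of this theorem for every polynomial $V$, with constants that depend only on the degree of $V$. All but a bounded number of the zeros lie within distance $O(n^{-1}\log n)$ of the support, in the metric of the associated quadratic differential, and this order is optimal. We also obtain a rate of convergence and a formula of Szeg\H{o} type. No regularity is assumed, so the estimates hold through all phase transitions. For a fixed analytic $V$ and an $S$-curve with arbitrary critical points, we show that the number of spurious zeros is at most an explicit genus. The proofs replace the local parametrices of the Riemann--Hilbert method by a Hermitian metric of bounded total curvature.
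\end{abstract}

\section{Introduction}

\subsection{Oscillatory integrals and complex orthogonality}

Let $V$ be a polynomial of degree $d\ge2$. There are $d$ sectors in which $\Re V\to+\infty$, and we call them valleys. Given a contour $\Gamma$ that joins two different valleys, we study the conditions
\begin{equation}\label{E:orth}
\int_\Gamma P_n(z)z^ke^{-nV(z)}\,dz=0,\qquad k=0,\dots,n-1 .
\end{equation}
A monic solution of degree $n$ need not exist, but there is always a nonzero solution of degree at most $n$. Throughout the paper $P_n$ denotes any such solution, and $n\ge2$.

The zeros of $P_n$ are the nodes of Gaussian quadrature on $\Gamma$. The rule for $V=-iz^r/r$ was introduced in \cite{DH} to evaluate the contribution of a stationary point to an oscillatory integral. When stationary points coalesce one is led to $nV=-i\omega p$, where $\omega$ is the frequency and $p$ is a polynomial phase with parameters \cite{HKL2}. Neither $\omega/n$ nor the parameters are fixed in such applications. One would therefore like to know where the nodes are for every $V$, with errors that do not depend on $V$.

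\subsection{The $S$-property}

The contour in \eqref{E:orth} may be deformed, and potential theory selects the deformation that attracts the zeros. Let $\Gamma$ be a piecewise smooth Jordan arc. Besides the situation above, we allow here a bounded arc and a function $V$ that is analytic near it. Let $\mu$ be the equilibrium measure of $\Gamma$ in the external field $\Re V$, see \cite{ST}, and put
\[
\gamma=\supp\mu,\qquad g(z)=\int\log(z-t)\,d\mu(t),\qquad U^\mu=-\Re g .
\]
For some constant $\ell$ we have
\begin{equation}\label{E:EL}
2U^\mu+\Re V=\ell\ \text{ on }\gamma,\qquad 2U^\mu+\Re V\ge\ell\ \text{ on }\Gamma .
\end{equation}

\begin{definition}\label{D:S}
The arc $\Gamma$ has the $S$-property if $\gamma$ is a finite union of analytic arcs and the function
\[
Q=\big(\tfrac12V'-g'\big)^2
\]
extends analytically across $\gamma$, except for possible simple poles at finite endpoints of $\Gamma$.
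\end{definition}

The absence of a jump of $Q$ expresses the usual equality of the two normal derivatives of $2U^\mu+\Re V$. We write $Q^{1/2}=\frac12V'-g'$. This function changes sign across $\gamma$, and $d\mu=\pi^{-1}|Q|^{1/2}|dz|$ there.

\begin{theorem}[Kuijlaars--Silva \cite{KS}]\label{T:KS}
For every polynomial $V$ of degree $d\ge2$ and any two valleys, some contour joining these valleys maximizes the equilibrium energy. It has the $S$-property, $\gamma$ is compact, and $Q$ is a polynomial of degree $2d-2$.
\end{theorem}

This builds on work of Rakhmanov \cite{Rak}; see also \cite{Ber}. The maximizer may be taken to be a Jordan arc, because passing to a subarc that joins the same valleys cannot lower the energy. Its two tails may be moved onto the bisectors of the valleys without affecting \eqref{E:EL}. We always choose $\Gamma$ in this way.

\subsection{Earlier results}

Gonchar and Rakhmanov \cite{GR}, extending work of Stahl \cite{St1}, proved that the normalized zero counting measures of $P_n$ converge weakly to $\mu$ when $\Gamma$ has the $S$-property; see \cite{MFR} for a survey. Their theorem gives no rate, and it allows $o(n)$ zeros to stay away from $\gamma$. Such zeros are called spurious. They are the main obstacle to uniform convergence of Gaussian rules and Pad\'e approximants \cite{St2}.

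Sharper results have come from Riemann--Hilbert analysis. Dea\~no, Huybrechs and Kuijlaars \cite{DHK} found the $S$-curve for $V=-iz^3/3$, showed that there are no spurious zeros, and derived strong asymptotics. They pointed to the determination of the curve as the obstacle for higher degrees. Further cubic and quintic curves were found in \cite{HKL}. Strong asymptotics for a regular arc is due to Aptekarev \cite{Apt}, and for noncritical configurations of several arcs to Bertola and Mo \cite{BM}; see also \cite{BBDY}. Particular critical points of cubic and quartic potentials are treated with Painlev\'e transcendents in \cite{DK,BT,BD}. Regularity or genericity is also assumed in the work on partition functions in \cite{GKL} and on Pad\'e approximants in \cite{AY}.

These restrictions come from the method. Each type of critical point needs its own local parametrix. On the real line the parametrices exist by a positivity argument \cite{DKMVZ}. For complex weights there is no positivity, and the local problems can fail to be solvable. To our knowledge, neither a rate in the Gonchar--Rakhmanov theorem nor estimates uniform in $V$ have been available for general polynomial potentials.

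\subsection{Outline of the paper}

The results are stated in Section \ref{S:results}.
\begin{itemize}
\item Theorem \ref{T:BMO} is the basic estimate. It bounds the joint size of $P_n$ and its Cauchy transform.
\item Theorem \ref{T:zeros} locates the zeros for all $V$ and $n$, and Proposition \ref{P:sharp} shows that its order is optimal.
\item Theorem \ref{T:strong} gives strong asymptotics with the same uniformity.
\item Theorem \ref{T:analytic} bounds the number of spurious zeros for any fixed analytic field. Corollary \ref{C:quad} applies it to quadrature.
\end{itemize}
The proofs occupy Sections \ref{S:BMO}--\ref{S:analytic}. Two ingredients are borrowed. Gluing flat metrics with exponentially small errors is familiar from the asymptotic theory of Hitchin's equations \cite{MSWW,Moc}, although we use no result of that theory. The Liouville--Green method was applied to the differential equation of non-Hermitian orthogonal polynomials by Nuttall \cite{Nut} and by Mart\'inez-Finkelshtein, Rakhmanov and Suetin \cite{MFRS}, for generalized Jacobi weights.

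\section{Statement of results}\label{S:results}

Except in Sections \ref{S:fixed} and \ref{S:analytic}, $V$ is an arbitrary polynomial of degree $d$, the contour $\Gamma$ is that of Theorem \ref{T:KS}, and \emph{all constants depend on $d$ only}. This applies to $C$ and $c$, which may change from line to line, and to the symbols $O$ and $\asymp$. Since $V$ may depend on $n$, fixed weights and the weights $e^{i\omega p}$ are included.

\subsection{The basic estimate}

For a disc $D$ let $v_D$ be the area mean of $v$ over $D$, and let
\[
\|v\|_*=\sup_D\,|v-v_D|_D
\]
be the BMO seminorm in the plane. We put
\[
\cC_n(z)=\frac1{2\pi i}\int_\Gamma\frac{P_n(t)e^{-nV(t)}}{t-z}\,dt .
\]

\begin{theorem}\label{T:BMO}
The function
\begin{equation}\label{E:v}
v=\log\max\Big(|P_n|e^{nU^\mu},\ |\cC_n|e^{n(\ell-U^\mu)}\Big)
\end{equation}
satisfies $\|v\|_*\le C$.
\end{theorem}

\subsection{Location of the zeros}

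Let $d_Q$ be the distance defined by the length element $|Q|^{1/2}|dz|$. Choose quantiles $x_1,\dots,x_n\in\gamma$, so that the part of $\Gamma$ preceding $x_k$ has $\mu$-measure $(k-\frac12)/n$. Consecutive quantiles on an arc of $\gamma$ are separated by length $\pi/n$. Our main result says that the zeros stay within $C\log n$ such spacings of the quantiles.

\begin{theorem}\label{T:zeros}
There is a constant $C=C(d)$ such that the following hold for all $V$, all pairs of valleys and all $n\ge2$.
\begin{enumerate}
\item[\rm(a)] We have $\deg P_n\ge n-d+2$, and all but at most $C$ zeros $z$ of $P_n$ satisfy
\[
d_Q(z,\gamma)\le C\,\frac{\log n}{n}.
\]
\item[\rm(b)] All but at most $C\log n$ zeros are simple and can be paired with distinct quantiles $x_k$ so that $d_Q(z,x_k)\le Cn^{-1}\log n$.
\item[\rm(c)] Let $|\gamma|$ be the Euclidean length of $\gamma$. For every bounded Lipschitz function $\varphi$,
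\[
\Big|\frac1n\sum_{P_n(z)=0}\varphi(z)-\int\varphi\,d\mu\Big|\le C\,\frac{\log n}{n}\Big(\|\varphi\|_\infty+|\gamma|\operatorname{Lip}\varphi\Big).
\]
\end{enumerate}
\end{theorem}

The logarithm in part (a) cannot be removed.

\begin{proposition}\label{P:sharp}
There is $c>0$ such that for every large $n$ one can find a cubic $V$ and two valleys for which at least $c\sqrt n$ zeros of $P_n$ satisfy $d_Q(z,\gamma)\ge cn^{-1}\log n$.
\end{proposition}

\subsection{Strong asymptotics}

\begin{theorem}\label{T:strong}
To each $P_n$ there correspond polynomials $A\not\equiv0$ and $E$, with $\deg A\le d-2$ and $\deg E\le 2d-4$, that have the following property. Let $\delta(z)$ be the Euclidean distance from $z$ to the zeros of $AQ$, and put
\[
R=n\delta|Q|^{1/2},\qquad
\Theta_n(z)=\frac{A(z)^{1/2}}{Q(z)^{1/4}}\exp\int^z\frac{E(t)\,dt}{A(t)Q^{1/2}(t)} .
\]
If $R(z)\ge C\log n$ and $d_Q(z,\gamma)\ge Cn^{-1}\log n$, then $P_n(z)\neq0$, and at the point $z$
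\begin{equation}\label{E:strong}
\Big|\frac{P_n'}{P_n}-ng'\Big|\le\frac C\delta,\qquad
\Big|\frac{P_n'}{P_n}-ng'-\frac{\Theta_n'}{\Theta_n}\Big|\le\frac{C}{R\,\delta}.
\end{equation}
\end{theorem}

For fixed $V$, integration of \eqref{E:strong} gives
\[
P_n=c_n\,\Theta_n\,e^{ng}\big(1+O(1/n)\big)
\]
on any fixed disc that keeps a positive distance from $\gamma$ and from the zeros of $AQ$. The implied constant now depends on $V$, the disc and this distance. The error is $O(1/n)$ even for critical potentials. All dependence on the type of the critical points is carried by the coefficients of $A$ and $E$.

\subsection{Analytic fields and Gaussian quadrature}\label{S:fixed}

For a fixed field the number of spurious zeros has an explicit bound, and $V$ need not be a polynomial. Let $e\in\{0,1,2\}$ be the number of finite endpoints of $\Gamma$ that lie in $\gamma$, and put
\[
\mathfrak g=\frac12\sum_{a\in\gamma}\ord_aQ+e-1 ,
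\]
where a simple pole has order $-1$. For a regular configuration of $k$ arcs we have $\mathfrak g=k-1$. In the setting of Theorem \ref{T:KS} we always have $\mathfrak g\le d-2$.

\begin{theorem}\label{T:analytic}
Fix $V$ and $\Gamma$. Assume either that they are as in Theorem \ref{T:KS}, or that $\Gamma$ is a bounded arc with the $S$-property and $V$ is analytic near $\Gamma$. There are constants $c_n\ne0$ such that every sequence of degrees tending to infinity has a subsequence along which
\[
c_nP_ne^{-ng}\to\Theta\ \text{ in }\overline\CC\setminus\gamma,\qquad
c_n\cC_ne^{n(g+\ell)}\to\Theta^*\ \text{ in }\CC\setminus\Gamma
\]
locally uniformly. The limits have the following properties.
\begin{enumerate}
\item[\rm(a)] Neither vanishes identically. Across the arcs of $\gamma$ each is the analytic continuation of the other, up to constants of modulus one.
\item[\rm(b)] The function $(\Theta\Theta^*)^2$ is rational, and $\Theta$ has at most $\mathfrak g$ zeros in $\overline\CC\setminus\gamma$.
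\end{enumerate}
In particular, every neighbourhood of $\gamma$ contains at least $n-\mathfrak g$ zeros of $P_n$ for all large $n$.
\end{theorem}

The functions in the theorem may be multivalued, but their moduli are single-valued, and convergence is meant for each branch. The bound $\mathfrak g$ cannot be lowered in general. For an even real potential with two regular cuts, for instance, every $P_n$ of odd degree vanishes at the origin. If $\mathfrak g=0$, then for large $n$ the monic polynomial of degree $n$ exists and has no spurious zeros. This is the case studied in \cite{DHK}.

The Gaussian rule for a function $f$ is the sum of the residues of $fT_n/P_n$, where
\[
T_n(z)=\int_\Gamma\frac{P_n(z)-P_n(t)}{z-t}\,e^{-nV(t)}\,dt .
\]
Suppose that $\Gamma$ is bounded, and let $\Sigma$ be a smooth Jordan curve around it. Let $I_n[f]$ be the sum of the residues inside $\Sigma$. For large $n$ this omits at most $\mathfrak g$ nodes.

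\begin{corollary}\label{C:quad}
Let $\rho>0$. If $f$ is analytic inside and on $\Sigma$, and $P_n$ has no zero within distance $\rho$ of $\Sigma$, then
\[
\Big|\int_\Gamma fe^{-nV}dz-I_n[f]\Big|\le C\max_\Sigma\Big(|f|\,e^{n(2U^\mu-\ell)}\Big),
\]
with $C$ independent of $n$ and $f$.
\end{corollary}

\section{Proof of Theorem \ref{T:BMO}}\label{S:BMO}

We write $P$ and $\cC$ for $P_n$ and $\cC_n$. After adding a real constant to $V$ we may assume that $\ell=0$. Put
\[
u=n\big(U^\mu+\tfrac12\Re V\big),\qquad y=2\,\partial u=nQ^{1/2}.
\]
The function $u$ is superharmonic and locally Lipschitz, with $|\nabla u|=|y|$. It is harmonic off $\gamma$, zero on $\gamma$ and nonnegative on $\Gamma$.

\subsection{Three entire functions}

Let $\Omega_1$ and $\Omega_2$ be the domains to the left and to the right of $\Gamma$. The restriction of $\cC$ to $\Omega_j$ extends to an entire function $\cC^{(j)}$, and $\cC^{(1)}-\cC^{(2)}=Pe^{-nV}$. Hence the entire functions
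\[
f_0=Pe^{-nV/2},\qquad f_1=-\cC^{(1)}e^{nV/2},\qquad f_2=\cC^{(2)}e^{nV/2}
\]
satisfy
\begin{equation}\label{E:sum}
f_0+f_1+f_2=0 .
\end{equation}
We regard $f=(f_0,f_1,f_2)$ as an entire function with values in the two-dimensional space $\mathcal H\subset\CC^3$ defined by \eqref{E:sum}.

By orthogonality,
\begin{equation}\label{E:decay}
\cC^{(j)}(z)=O(z^{-n-1})\qquad\text{as }z\to\infty\text{ in }\overline{\Omega_j}.
\end{equation}
The constant here may depend on $V$ and $P$. Rotating the tails of $\Gamma$ shows that \eqref{E:decay} holds in a slightly larger sector, so it may be differentiated.

Define
\[
W_0=\{u>0\},\qquad W_1=\{u<0\}\cap\Omega_1,\qquad W_2=\{u<0\}\cap\Omega_2 .
\]
These open sets partition $\{u\ne0\}$, because $u\ge0$ on $\Gamma$. Let $b_j=-|u|$ on $W_j$ and $b_j=|u|$ elsewhere. Then $b_0=-u$, and each $b_j$ is locally Lipschitz with $|\nabla b_j|=|y|$. For $z\in\CC$ define a norm on $\mathcal H$ by
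\[
\|h\|_z=\max_j|h_j|e^{-b_j(z)} .
\]
At a point of $\Omega_j$, the terms of $\|f\|_z$ with indices $0$ and $j$ are the two terms in \eqref{E:v}. By \eqref{E:sum} the third term is at most their sum. Hence
\begin{equation}\label{E:vnorm}
\log\|f(z)\|_z=v(z)+O(1).
\end{equation}
By \eqref{E:decay} and $\deg P\le n$, the function $v$ is bounded above in $\CC$.

\subsection{Two families of discs}

Let $Z$ be a set of at most $3d$ points that contains the zeros of $Q$. In this section $Z$ is just the zero set of $Q$; in Section \ref{S:zeros} it will be larger. Put
\[
\delta(z)=\dist(z,Z),\qquad R(z)=\delta(z)|y(z)|,\qquad D_z=D(z,\varepsilon\delta(z)),\qquad \varepsilon=10^{-5}/d .
\]
We write $tD$ for the disc concentric with $D$ whose radius is $t$ times as large.

Let $z\notin Z$, and let $\phi$ be a primitive of an analytic branch of $nQ^{1/2}$ on $100D_z$. On this disc $|\phi''/\phi'|\le d/\delta(z)$. Consequently $\phi'$, $\delta$ and $R$ vary there by less than one percent, and $\phi$ maps every subdisc conformally onto a convex domain.

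\begin{lemma}\label{L:discs}
Let $T>0$.
\begin{enumerate}
\item[\rm(a)] There are at most $3d$ closed discs $B$, with centres in $Z$ and radii $r_B$, such that the discs $4B$ are disjoint,
\[
\{R<T\}\subset\bigcup\tfrac14B,\qquad\text{and}\qquad r_B\max_{4B}|y|\le CT .
\]
\item[\rm(b)] If the discs $\frac1{10}D_{z_\alpha}$ are disjoint, then at most $C$ of their centres satisfy $T\le R(z_\alpha)\le2T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M(a,r)=r\max_{|t-a|\le r}|y(t)|$. Since $y^2$ is a polynomial of degree $2d-2$,
\begin{equation}\label{E:doubling}
sM(a,r)\le M(a,sr)\le s^dM(a,r),\qquad s\ge1 .
\end{equation}
Let $a$ be a point of $Z$ nearest to $z$. If $|t-a|\le\delta(z)$ and $Q(a')=0$, then $|t-a'|\le3|z-a'|$. Therefore
\begin{equation}\label{E:RM}
3^{-d}M(a,\delta(z))\le R(z)\le M(a,\delta(z)).
\end{equation}
For given $a$, the condition $T\le R(z)\le 2T$ thus confines $\delta(z)=|z-a|$ to an interval whose endpoints have bounded ratio. Part (b) follows by comparing areas.

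For (a), start with the discs $B$ centred at the points $a\in Z$ for which $M(a,r_B/4)=3^dT$. By \eqref{E:RM} the discs $\frac14B$ cover $\{R<T\}$. If $4B$ meets $4B'$ and $r_B\ge r_{B'}$, discard $B'$ and replace $B$ by $40B$. This preserves the covering. The process stops after at most $3d$ steps, and \eqref{E:doubling} gives the bound.
\end{proof}

We call the discs in (a) the \emph{discs of level $T$}. On $4B$ we have $R\le CT$, and the oscillations of $u$ and $b_j$ are at most $CT$. Since $\Delta u=-2\pi n\mu$, the divergence theorem also gives
\begin{equation}\label{E:mass}
n\mu(B)\le CT .
\end{equation}

We say that a pair $\{j,k\}\subset\{0,1,2\}$ is \emph{adapted} to a disc $D$ if $D$ does not meet $W_l$, where $l$ is the third index, and $b_j=-b_k$ is harmonic in $D$.

\begin{lemma}\label{L:adapted}
Every disc $D\subset100D_z$ has an adapted pair. If $D\cap\gamma=\emptyset$, the pair can be chosen to contain $0$. Otherwise it is $\{1,2\}$, and $\gamma\cap D$ is a single arc that divides $D$ into two parts.
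\end{lemma}

\begin{proof}
Work in the convex domain $\phi(D)$. Off $\gamma$ we have $y=\pm\phi'$, and the sign changes across $\gamma$. Hence $\gamma$ has no free end in $D$. As $u=0$ on $\gamma$, the set $\phi(\gamma\cap D)$ consists of full vertical chords. So $u$ is a concave, piecewise linear function of $\Re\phi$ with slopes $\pm1$, and it can have a corner only where it vanishes. After a change of the sign and additive constant of $\phi$, either $u=\Re\phi$ or $u=-|\Re\phi|$.

In the first case $D\cap\gamma=\emptyset$. The set $D\cap\{u<0\}$ is connected and disjoint from $\Gamma$, so it lies in $W_j$ for one $j\in\{1,2\}$. Then $\{0,j\}$ is adapted. In the second case the two parts of $D\setminus\gamma$ lie on opposite sides of $\Gamma$, and $\{1,2\}$ is adapted.
\end{proof}

For each $z\notin Z$ we fix a pair $\{j,k\}$ adapted to $10D_z$, containing $0$ whenever $\gamma$ misses this disc. We normalize $\phi$ by $\Re\phi=b_j$ and put
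\begin{equation}\label{E:theta}
\theta_j=f_je^{-\phi},\qquad\theta_k=f_ke^{\phi}.
\end{equation}
These functions are analytic in $10D_z$, and $|\theta_i|=|f_i|e^{-b_i}$.

\subsection{A metric of bounded total curvature}

A family of Hermitian norms on $\mathcal H$ is called \emph{flat} on a disc if it has the form $|L(t)h|$, where $L(t):\mathcal H\to\CC^2$ is invertible and analytic in $t$. On $10D_z$ we use the flat norm
\begin{equation}\label{E:flat1}
\big(|h_j|^2e^{-2b_j(t)}+|h_k|^2e^{-2b_k(t)}\big)^{1/2}.
\end{equation}
It is comparable to $\|h\|_t$, by \eqref{E:sum} and because $b_l=|u|\ge\max(b_j,b_k)$. If $B$ is a disc of level $1$ with centre $a$, then on $4B$ we use the constant norm
\begin{equation}\label{E:flat2}
\Big(\sum_j|h_j|^2e^{-2b_j(a)}\Big)^{1/2}.
\end{equation}
It is comparable to $\|h\|_t$, because the $b_j$ have bounded oscillation on $4B$.

By Vitali's lemma, the complement of the discs $\frac12B$ is covered by discs $\frac12D_\alpha$, where $D_\alpha=D_{z_\alpha}$, the centres lie in this complement, and the discs $\frac1{10}D_\alpha$ are disjoint. Together, the $D_\alpha$ and the $B$ cover $\CC$ with bounded overlap, and members that meet have comparable radii. Take a smooth partition of unity subordinate to this cover, whose derivatives of order $s\le 2$ are $O(r^{-s})$ on a member of radius $r$. Let $N_t(h)^2$ be the corresponding convex combination of the squares of \eqref{E:flat1} and \eqref{E:flat2}. By \eqref{E:vnorm},
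\[
\tilde v(t):=\log N_t(f(t))=v(t)+O(1).
\]

We next compare the flat norms on overlaps. Any two are comparable on a neighbourhood of the overlap of proportional size. So the analytic transition matrix and its inverse are bounded, and Cauchy's estimates control their derivatives.

For two discs $D_\alpha$ and $D_\beta$ more is true. If their pairs coincide, then so do their norms. Otherwise the pairs are $\{j,k\}$ and $\{j,l\}$, and both are adapted to $2D_\alpha$. On this disc $b_j=-|u|$ is a nonpositive harmonic function with gradient of size $|y|$. Hence $b_j\le-cR(z_\alpha)$ on $\frac32D_\alpha$. By \eqref{E:sum},
\[
h_le^{\phi}=-h_ke^{\phi}-e^{2\phi}\,h_je^{-\phi},\qquad |e^{2\phi}|=e^{2b_j}.
\]
The transition matrix is therefore a constant unitary matrix plus $O(e^{-cR(z_\alpha)})$.

Put $\epsilon=e^{-cR(z_\alpha)}$ for the member $D_\alpha$ and $\epsilon=1$ for a member $B$. Note that $R(z_\alpha)\le C$ if $D_\alpha$ meets some $B$. We have shown that, in the flat frame of a member of radius $r$, the Gram matrix $H$ of $N$ satisfies
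\[
H\asymp I,\qquad r|\nabla H|+r^2|\nabla^2H|\le C\epsilon .
\]
For an analytic vector $\theta\not\equiv0$ this implies
\begin{equation}\label{E:curv}
\Delta\log(\theta^*H\theta)\ge-C\epsilon r^{-2}.
\end{equation}
Indeed, at a given point $t_0$ we can choose a matrix $L(t)$, affine in $t$, with $L^*HL=I+O(\epsilon r^{-2}|t-t_0|^2)$. Then $\log(\theta^*H\theta)$ differs from the subharmonic function $\log|L^{-1}\theta|^2$ by $O(\epsilon r^{-2}|t-t_0|^2)$. Zeros of $\theta$ only contribute positive point masses.

\subsection{End of the proof}

By \eqref{E:curv} we have $\Delta\tilde v\ge-2\pi\sigma$ for a positive measure $\sigma$ of mass
\[
\sigma(\CC)\le C+C\sum_\alpha e^{-cR(z_\alpha)}\le C .
\]
The last step uses $R(z_\alpha)\ge1$ and Lemma \ref{L:discs}(b). The density of $\sigma$ is locally bounded and decays rapidly at infinity. Since $\tilde v$ is bounded above, the function
\[
s(z)=\tilde v(z)+\int\log|z-t|\,d\sigma(t)
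\]
is subharmonic and at most $\sigma(\CC)\log|z|+\mathrm{const}$ for large $z$. Its Riesz measure $\tau$ thus has mass at most $\sigma(\CC)$. By the Hadamard representation \cite[Ch.~4]{HK},
\[
s(z)=\mathrm{const}+\int\big(\log|z-t|-\log^+|t|\big)\,d\tau(t).
\]
The BMO seminorm of $\log|z-t|$ is an absolute constant. Hence $\|\tilde v\|_*\le C$, and Theorem \ref{T:BMO} follows. \qed

\medskip
We shall use the theorem through the standard inequality
\begin{equation}\label{E:means}
|w_D-w_{D'}|\le C\|w\|_*\log(2r'/r),
\end{equation}
valid for discs $D\subset D'$ of radii $r$ and $r'$.

\section{Proofs of Theorems \ref{T:zeros} and \ref{T:strong}}\label{S:zeros}

Theorem \ref{T:BMO} controls the larger of the two functions \eqref{E:theta}. To control both, we need a lower bound for their Wronskian.

\subsection{The differential equation}

Put $A=f_0f_1'-f_0'f_1$ and $A_1=f_0''f_1'-f_0'f_1''$. On both sides of $\Gamma$,
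\begin{equation}\label{E:A}
A=P'\cC-P\cC'-nV'P\cC .
\end{equation}
By \eqref{E:decay} and Liouville's theorem, $A$ and $A_1$ are polynomials, and
\begin{equation}\label{E:degA}
\deg A\le d-2-(n-\deg P).
\end{equation}

Moreover $A\not\equiv0$. Otherwise both $\cC^{(j)}$ would be constant multiples of $Pe^{-nV}$. Each $\Omega_j$ contains a direction in which $\Re V\to-\infty$, so both would vanish by \eqref{E:decay}. This would give $P\equiv0$. In particular \eqref{E:degA} proves that $\deg P\ge n-d+2$.

All three functions $f_j$ solve
\begin{equation}\label{E:ode}
Af''-A'f'=A_1f .
\end{equation}
Equivalently, $F=A^{-1/2}f$ solves $F''=qF$, where $q$ is rational with poles only at zeros of $A$.

From now on $Z$ is the zero set of $AQ$, so that $\delta$ and $R$ are as in Theorem \ref{T:strong}. For $z\notin Z$ we define
\[
m(z)=v_{D_z},\qquad \eta(z)=\frac{|A(z)|}{|y(z)|}\,e^{-2m(z)} .
\]
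We also put $G=P'/P-ng'$, so that $f_0'/f_0=G-y$.

\subsection{Local form of the solutions}

\begin{lemma}\label{L:local}
There is a constant $K$ such that the following hold whenever $R=R(z)\ge K$. Write $D=D_z$ and $m=m(z)$.
\begin{enumerate}
\item[\rm(a)] On $5D$ equation \eqref{E:ode} has solutions $e_\pm=\lambda_\pm e^{\pm\phi}$ with $|\log\lambda_\pm|\le C$.
\item[\rm(b)] There are numbers $a_j,a_k$ with $\max(|a_j|,|a_k|)\asymp1$ such that on $3D$
\[
e^{-m}\theta_j=a_j\lambda_++O(e^{-cR}),\qquad e^{-m}\theta_k=a_k\lambda_-+O(e^{-cR}).
\]
Moreover $\eta(z)\asymp|a_ja_k+O(e^{-cR})|$.
\item[\rm(c)] If $\gamma\cap10D=\emptyset$ and the mean of $|G|$ over $4D$ is at most $|y(z)|/300$, then $P\ne0$ and $|G|\le C/\delta(z)$ in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\log\max(|\theta_j|,|\theta_k|)$ is subharmonic in $10D$ and equals $v+O(1)$. By Theorem \ref{T:BMO} and \eqref{E:means},
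\begin{equation}\label{E:upper}
|\theta_j|,\,|\theta_k|\le Ce^m\quad\text{on }8D .
\end{equation}
One of the two functions, call it $\theta$, has $\sup_D|\theta|\ge ce^m$. By Jensen's formula $\theta$ has a bounded number of zeros in $\frac{15}2D$. Dividing these out and using Harnack's inequality, we find a concentric circle in $7D\setminus6D$ on which $|\theta|\ge ce^m$.

On this circle $\theta'/\theta=O(\delta^{-1})$ and $\theta''/\theta=O(\delta^{-2})$. Substituting $F=A^{-1/2}\theta e^{\pm\phi}$ in $q=F''/F$ gives
\[
q=\phi'^2\big(1+O(1/R)\big).
\]
By the maximum principle this holds throughout $6D$.

Hence a primitive $\xi$ of $q^{1/2}$ satisfies $\xi=\phi+O(1)$. For large $K$ it maps $5D$ conformally onto a convex domain of diameter $O(R)$. In the variable $\xi$, the function $w=q^{1/4}F$ solves $w''=(1+O(R^{-2}))w$. The Liouville--Green theorem \cite[Ch.~6, Thm.~11.1]{Olv} gives solutions $e^{\pm\xi}(1+O(1/R))$. Here the paths of integration are segments issuing from the points where $\Re\xi$ is extremal. Since $\log A$ and $\log q$ have bounded oscillation on $5D$, part (a) follows.

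(b) On $4D$ we have $e_\pm'=\pm\phi'e_\pm(1+O(1/R))$. So any solution $h=\alpha e_++\beta e_-$ satisfies
\[
|\alpha e_+|+|\beta e_-|\le C\big(|h|+|h'/\phi'|\big).
\]
Write $e^{-m}f_j=a_je_++\beta e_-$ and $e^{-m}f_k=\alpha e_++a_ke_-$. By \eqref{E:upper} and Cauchy's estimate, the quantities $a_j$, $a_k$, $\beta e^{-2\phi}$ and $\alpha e^{2\phi}$ are bounded on $4D$.

From any point of $3D$ one can change $\Re\phi$ by $\pm cR$ without leaving $4D$. The last two quantities are therefore $O(e^{-cR})$ on $3D$. This gives the two formulas, and $\sup_D|\theta|\ge ce^m$ gives $\max(|a_j|,|a_k|)\ge c$ for large $K$. Finally, the Wronskian of $f_j,f_k$ is $\pm A$, and that of $e_+,e_-$ has modulus $\asymp|y|$. So $\eta\asymp|a_ja_k-\alpha\beta|$.

(c) Take $k=0$, so that $\Re\phi=u$ and $\phi'=y$. With new constants $\alpha,\beta$,
\[
\theta_0=\alpha\lambda_+e^{2\phi}+\beta\lambda_-,\qquad G=\theta_0'/\theta_0 .
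\]
Suppose that $|\alpha e^{2\phi}|\ge|\beta|$ somewhere in $3D$. Moving in the direction of increasing $u$, we find a disc in $4D$, with a quarter of the radius of $D$, on which $|\beta|\le e^{-cR}|\alpha e^{2\phi}|$. On this disc $G=2y(1+O(1/R))$, which contradicts the bound on the mean. Hence $|\alpha e^{2\phi}|<|\beta|$ on $3D$. Then $|\alpha e^{2\phi}|\le e^{-cR}|\beta|$ on $2D$, and the claim follows.
\end{proof}

\subsection{Reduction to discs of level comparable to $n$}\label{S:far}

Suppose that $R(z)\ge K_0n$, where $K_0$ is a large constant. Then $\gamma$ misses $10D_z$. Otherwise, by Lemma \ref{L:adapted}, an arc of $\gamma$ would cross $20D_z\setminus10D_z$, and its mass would be at least $cR/n>1$.

The function $G$ is the Cauchy transform of a signed measure of total variation at most $2n$. So the mean of $|G|$ over $4D_z$ is at most $Cn/\delta(z)$, and Lemma \ref{L:local}(c) applies. We obtain
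\begin{equation}\label{E:far}
P\neq0\ \text{ and }\ |G|\le C/\delta(z)\ \text{ in }D_z\qquad\text{if }R(z)\ge K_0n .
\end{equation}

Let $\cB$ range over the discs of level $K_0n$. The discs $\frac14\cB$ contain $\gamma$ and all zeros of $P$. Integrating $G$ over $\partial\cB$ gives
\begin{equation}\label{E:count}
\#\{\text{zeros of }P\text{ in }\cB\}=n\mu(\cB)+O(1).
\end{equation}

\subsection{A lower bound for the Wronskian}

\begin{lemma}\label{L:wronskian}
There are constants $K_2$ and $n_0$ with the following property. If $n\ge n_0$ and $\cB$ contains a point $x\in\gamma$ with $R(x)\ge K_2$, then
\[
\eta(z)\ge n^{-C}\qquad\text{for all }z\in\cB\text{ with }R(z)\ge1 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:local}(b) we can fix $K_1\ge K$ and $\eta_0>0$ as follows. If $R(z)\ge K_1$ and $\eta(z)\le\eta_0$, then one of $|\theta_j|,|\theta_k|$ exceeds ten times the other throughout $D_z$. We call its index dominant.

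We claim that some $z_*\in\cB$ has $R(z_*)\ge K_1$ and $\eta(z_*)>\eta_0$. Suppose not. For $z\in\cB$ with $R(z)\ge K_1$, put $Y=2\,\partial b_i$ on $D_z$, where $i$ is the dominant index. This is an analytic branch of $nQ^{1/2}$.

These branches agree on overlaps. That is clear if the two pairs coincide. If the pairs are $\{j,k\}$ and $\{j,l\}$, then on the overlap $b_k=b_l=-b_j\ge0$, and $\big||\theta_k|-|\theta_l|\big|\le|\theta_j|$ by \eqref{E:sum}. So $j$ is dominant for both pairs or for neither, and $Y$ is the same.

Consider the discs $B$ of level $K_1$. If $n_0$ is large, each lies in $\frac12\cB'$, where $\cB'$ is the disc of level $K_0n$ that contains its centre. Indeed, otherwise $\cB'\subset5B$, and \eqref{E:doubling} would give $R\le CK_1$ on $\partial\cB'$. Let $X$ be the union of $\gamma$ and of those $B$ that meet $\gamma$. Then $|u|\le CK_1$ on $X$.

The ratio $Y/y=\pm1$ is locally constant on the part of $\cB$ outside $\gamma$ and outside the interiors of the discs $B$. It changes sign across $\gamma$. It is constant on the boundary of each $B\subset\cB$ that misses $\gamma$, and we extend it by that constant to $B$. This gives a locally constant sign on $\cB\setminus X$, which is constant on $\partial\cB$.

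Let $O$ be the open set on which the sign has the opposite value. Then $\partial O\subset X$ and $u$ is harmonic in $O$. Hence $|u|\le CK_1$ in $O$. On the other hand, if $K_2$ is large then $D_x$ meets no disc $B$, so one of the two parts of $D_x\setminus\gamma$ lies in $O$. On that part $\sup|u|\ge cK_2$. For large $K_2$ this is a contradiction, and the claim is proved.

By the mean value property, $\log\eta(z)$ is the mean over $D_z$ of
\[
w=\log|A|-\log|y|-2v .
\]
By Theorem \ref{T:BMO}, $\|w\|_*\le C$. If $z\in\cB$ and $R(z)\ge1$, then $\delta(z)\ge1/|y(z)|\ge r_\cB/(Cn)$. So \eqref{E:means} gives $|\log\eta(z)-w_{2\cB}|\le C\log n$. Applying this to both $z$ and $z_*$ proves the lemma.
\end{proof}

The next proposition collects what we have obtained.

\begin{proposition}\label{P:main}
There is a constant $C_1$ such that, for every sufficiently large constant $C_0$, the following hold whenever $R(z)\ge\Lambda:=C_0\log n$.
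\begin{enumerate}
\item[\rm(i)] If $\gamma\cap10D_z=\emptyset$, then $P\ne0$ and $|G|\le C/\delta(z)$ in $D_z$.
\item[\rm(ii)] Otherwise $R(z)\le K_0n$ and $n\,d_Q(z,\gamma)\le|u(z)|$. In $2D_z$ the functions $\theta_1,\theta_2$ have no zeros, and
\[
|\theta_i'/\theta_i|\le C/\delta(z),\qquad\big|\log|\theta_1/\theta_2|\big|\le C_1\log n .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Points with $R(z)\ge K_0n$ were treated in Section \ref{S:far}. If $C_0$ is large, this covers all $n<n_0$. So let $n\ge n_0$, $R(z)<K_0n$ and $z\in\frac14\cB$.

Suppose first that $R<K_2$ on $\gamma\cap\cB$. Then $\gamma$ misses $10D_z$ for large $C_0$. By \eqref{E:mass} and \eqref{E:count}, both $n\mu(\cB)$ and the number of zeros in $\cB$ are bounded. So in $\cB$ the function $G$ is the sum of an analytic function and the Cauchy transform of a measure of bounded variation on $\frac14\cB$. The analytic function is $O(1/r_\cB)$, by \eqref{E:far} and the maximum principle. Thus the mean of $|G|$ over $4D_z$ is $O(1/\delta(z))$, and Lemma \ref{L:local}(c) gives (i).

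In the remaining case Lemma \ref{L:wronskian} applies. For large $C_0$, Lemma \ref{L:local}(b) shows that $n^{-C}\le|a_j|,|a_k|\le C$ and that its error terms are negligible. So on $3D_z$ each of $\log\theta_j$ and $\log\theta_k$ is a constant plus $O(1)$, and the real parts of the two constants differ by $O(\log n)$. This gives the estimates in (ii). It also gives (i), since there $G=\theta_0'/\theta_0$.

Finally, in case (ii) we have $u=-|\Re\phi|$ on $100D_z$. The horizontal segment from $\phi(z)$ to the imaginary axis lies in $\phi(100D_z)$, and so $n\,d_Q(z,\gamma)\le|u(z)|$.
\end{proof}

\subsection{Proof of Theorem \ref{T:zeros}}

\subsubsection{Proof of part (a)}

In case (ii) of Proposition \ref{P:main} we have $f_0=-\theta_je^\phi-\theta_ke^{-\phi}$, with $\{j,k\}=\{1,2\}$. So the zeros of $P$ in $2D_z$ are the solutions of
\begin{equation}\label{E:zeros}
\phi+\tfrac12\log(\theta_j/\theta_k)\in\pi i\big(\mathbb Z+\tfrac12\big).
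\end{equation}
At these points $|u|\le\frac12C_1\log n$. Hence every zero with $R\ge\Lambda$ satisfies the required bound.

The other zeros lie in the discs $B$ of level $\Lambda$. If $4B$ meets $\gamma$, then all points of $B$ are within $d_Q$-distance $C\Lambda/n$ of $\gamma$. If not, then $|G|\le C/r_B$ on $\partial B$ by case (i), and the argument principle shows that $B$ contains at most $C$ zeros. There are at most $3d$ such discs, so part (a) is proved.

\subsubsection{Proof of part (b)}

By \eqref{E:mass}, the part of $\gamma$ where $R<\Lambda$ has mass $O(n^{-1}\log n)$. On the rest we have $\Lambda\le R\le K_0n$. By Vitali's lemma and Lemma \ref{L:discs}(b), this rest is covered by $O(\log n)$ discs $D_x$ centred on it. Cut the arcs $\gamma\cap D_x$ at all their endpoints. We obtain $O(\log n)$ disjoint open arcs $I$, each contained in some $D_x$, with
\[
\sum_In\mu(I)\ge n-C\log n .
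\]

To $I$ we attach the rectangle in $2D_x$ defined by $\Im\phi\in\Im\phi(I)$ and $|\Re\phi|\le C_1\log n$. For large $C_0$ it lies in $\frac32D_x$. Different arcs have disjoint rectangles, because the gradient line of $u$ through a point of a rectangle reaches $\gamma$ in the corresponding arc.

As a function of $\phi$, the left side of \eqref{E:zeros} has derivative $1+O(1/R)$ on the convex set $\phi(2D_x)$. It is therefore univalent. It equals $\phi+\kappa+O(1)$ for a real constant $\kappa$ with $|\kappa|\le\frac12C_1\log n$. So the zeros are simple, and along $I$ they form a sequence
\[
\phi(z_\nu)=-\kappa+\pi i\nu+O(1)
\]
indexed by consecutive integers $\nu$.

Since $n\,d\mu=|d\phi|/\pi$, the values of $\phi$ at the quantiles in $I$ form a progression with difference $\pi i$. With $O(1)$ exceptions, these quantiles can thus be paired with zeros in the rectangle so that
\begin{equation}\label{E:pair}
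|\phi(z_\nu)-\phi(x_k)|\le C\log n .
\end{equation}
Summing over $I$ gives at least $n-C\log n$ pairs, which proves part (b).

\subsubsection{Proof of part (c)}

Dropping one more pair from each $I$ if necessary, we may assume that $I$ carries at most $n\mu(I)\asymp|y(x)|\,|I|$ pairs. By \eqref{E:pair} each pair has $|z_\nu-x_k|\le C\log n/|y(x)|$. The sum of these distances over all pairs is therefore at most $C|\gamma|\log n$, and
\[
\Big|\sum_{P(z)=0}\varphi(z)-\sum_k\varphi(x_k)\Big|\le C\log n\,\big(\|\varphi\|_\infty+|\gamma|\operatorname{Lip}\varphi\big).
\]
The second sum differs from $n\int\varphi\,d\mu$ by at most the variation of $\varphi$ along $\gamma$, with the jumps between components included. Both ends of a component are zeros of $Q$, so there are at most $d-1$ components. Part (c) follows. \qed

\subsection{Proof of Theorem \ref{T:strong}}

We first show that, under the hypotheses of the theorem,
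\begin{equation}\label{E:GG}
|G(z)|\le C/\delta(z),\qquad|G'(z)|\le C/\delta(z)^2 .
\end{equation}
In case (i) of Proposition \ref{P:main} this is immediate. In case (ii) we have $|u(z)|\ge n\,d_Q(z,\gamma)$, which we may assume is at least $(C_1+1)\log n$. Label the pair so that $z\in W_j$. Near $z$, the function $G$ is the logarithmic derivative of
\[
f_0e^\phi=-\theta_k(1+\rho),\qquad\rho=e^{2\phi}\theta_j/\theta_k .
\]
Here $|\rho(z)|\le n^{-2}$ and $|y|\le Cn/\delta$. So $\rho'(z)=O(1/\delta)$ and $\rho''(z)=O(1/\delta^2)$, and \eqref{E:GG} follows.

Now insert $f_0'/f_0=G-y$ in \eqref{E:ode}. With $E=(n^2QA-A_1)/(2n)$, the result is the identity
\[
G=\frac{A'}{2A}-\frac{Q'}{4Q}+\frac{E}{AQ^{1/2}}+\frac1{2y}\Big(G'+G^2-\frac{A'}AG\Big).
\]
The first three terms add up to $\Theta_n'/\Theta_n$. By \eqref{E:GG} the last term is $O(1/(R\delta))$. Since $G$ decays like $1/z$ or faster at infinity, the identity also gives $\deg E\le\deg A+d-2$. \qed

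\section{Proof of Proposition \ref{P:sharp}}

Fix a large $n$ and take
\[
nV(z)=\frac{z^2}2-\frac{z^3}{3L}.
\]
We let $L\to\infty$ along a sequence of solutions of $L^{2n-1}e^{-L^2/6}=\sqrt n\,(n-1)!$ for which $\arg L\to\pi/4$. Let $\Gamma$ run from the valley near $\arg z=13\pi/12$ to the valley near $\arg z=5\pi/12$. It is homologous to the sum of the steepest descent paths through the saddles $0$ and $L$. Therefore
\[
\int_\Gamma z^ke^{-nV}dz=\int_{\mathbb R}x^ke^{-x^2/2}dx+o(1)+i\sqrt{2\pi}\,L^ke^{-L^2/6}(1+o(1)).
\]
For $k\le2n-2$ the last term tends to zero, and for $k=2n-1$ it tends to $i\sqrt{2\pi n}\,(n-1)!$. Hence the monic $P_n$ exists for large $L$ and converges to
\[
H_n-i\sqrt n\,H_{n-1}=H_n-in^{-1/2}H_n',
\]
where $H_n$ is the monic Hermite polynomial for the weight $e^{-x^2/2}$.

The function $H_ne^{-z^2/4}$ is even or odd and solves $F''=-p^2F$, with $p=(n+\frac12-\frac14z^2)^{1/2}$. In $|z|\le\sqrt n$ the Liouville--Green solutions and their derivatives have relative error $O(1/n)$. So in this disc the zeros of the limit polynomial are given by
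\[
\exp\Big(2i\int_0^zp\,dt\Big)=\pm\frac{z/2+i(\sqrt n-p)+O(n^{-1/2})}{z/2+i(\sqrt n+p)+O(n^{-1/2})}.
\]
For $2\le x\le\sqrt n/2$, the logarithm of the right side is $\log(x/\sqrt n)+O(1)$ on the disc $|z-x|\le x/2$. We solve the equation as we did \eqref{E:zeros}. With $x=2$ we find at least $c\sqrt n$ zeros that have $\sqrt n\,\Im z\asymp\log n$. With $x=\sqrt n/2$ we find at least $cn$ zeros that have $\sqrt n\,\Im z=O(1)$.

Pass to a subsequence along which $n\mu$ converges vaguely to a measure $\nu$ of mass $s\le n$. The Cauchy transforms converge in $L^1_{\rm loc}$. So $n^2Q$ converges to a polynomial that equals $\big(z/2-\int d\nu(t)/(z-t)\big)^2$ almost everywhere. Its behaviour at infinity shows that this polynomial is $z^2/4-s$. The zeros of $P_n$ stay bounded, so Theorem \ref{T:zeros}(b) gives $s\ge n/2$.

Thus $Q$ has no zeros in $|z|\le\sqrt n$ for large $L$. By the proof of Lemma \ref{L:adapted} and analytic continuation, in this disc
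\[
|u(z)|=\Big|c_L+\Im\int_0^z\big(s-\tfrac14t^2\big)^{1/2}dt\Big|+o(1)
\]
with a real constant $c_L$. The imaginary part of the integral is at least $c\log n$ on the first group of zeros, and it is $O(1)$ on the second. Whatever the value of $c_L$, we have $|u|\ge c'\log n$ on one of the two groups. Since $|u(z)|\le n\,d_Q(z,\gamma)$, the proposition follows. \qed

\section{Proof of Theorem \ref{T:analytic}}\label{S:analytic}

Constants may now depend on $V$ and $\Gamma$. We again take $\ell=0$, and we put
\[
\theta_P=Pe^{-ng},\qquad\theta_\cC=\cC e^{ng},\qquad\text{so that }\ v=\log\max(|\theta_P|,|\theta_\cC|).
\]

\subsection{The basic estimate for a bounded arc}

In the setting of Theorem \ref{T:KS}, let $Z$ be the zero set of $Q$, let $\Omega=\CC$, and let $\tilde v$ be the function of Section \ref{S:BMO}. We now construct $\tilde v$ for a bounded arc.

Let $Z$ consist of the two endpoints and the zeros of $Q$ on $\Gamma$. Prolong $\Gamma$ by short tangent segments at both ends. Choose a Jordan domain $\Omega\supset\Gamma$ that the prolonged arc divides into two parts $\Omega_1,\Omega_2$. We take it so small that $V$ is analytic on its closure and $Q$ has no zeros there outside $Z$.

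On $\Omega$ minus the two closed segments, the objects $f_j$, $W_j$ and $b_j$ are defined as in Section \ref{S:BMO}. Take $\varepsilon$ so small that $100D_z$ lies in this domain whenever $10D_z$ meets $\Gamma$, and that $\phi$ has the same mapping properties on it as before. Lemma \ref{L:adapted} then holds for these discs.

We use three kinds of flat norms.
\begin{itemize}
\item On discs $D_z$ for which $10D_z$ meets $\Gamma$, we use \eqref{E:flat1}.
\item On the other discs, and outside a neighbourhood of $\Gamma$, we use the norm $(|\theta_P|^2+|\theta_\cC|^2)^{1/2}$. This does not involve $V$. On overlaps with discs of the first kind it is \eqref{E:flat1} for the adapted pair $\{0,1\}$ or $\{0,2\}$.
\item Around $a\in Z$ we take the disc $B$ of radius $r_B=n^{-2/(2+\ord_aQ)}$, so that $u$ has bounded oscillation on $4B$. If $a$ is not an endpoint we use \eqref{E:flat2}. At an endpoint the function
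\[
\tilde f=\cC e^{nV/2}\pm\frac{f_0}{2\pi i}\log\frac{z-a}{r_B},
\]
with the cut along $\Gamma$ and the appropriate sign, is analytic in $4B$. There we use $(|f_0|^2e^{2u(a)}+|\tilde f|^2e^{-2u(a)})^{1/2}$.
\end{itemize}
The last norm is comparable to the others on $4B\setminus\frac14B$, because the logarithm is bounded there and $u(a)\ge0$.

The overlaps are estimated as in Section \ref{S:BMO}, and two norms of the second kind agree exactly. Near $a\in Z$ we have $R\asymp(|z-a|/r_B)^{1+(\ord_aQ)/2}$, and the exponent is at least $\frac12$. Elsewhere along $\Gamma$ we have $R\asymp n$. Hence $\sum_\alpha e^{-cR(z_\alpha)}$ is again bounded.

The functions $\theta_P$ and $\theta_\cC$ are analytic at infinity, so the end of the proof of Theorem \ref{T:BMO} applies. It gives a function $\tilde v$ with $\|\tilde v\|_*\le C$ and $\tilde v=v+O(1)$ outside the discs $B$.

\subsection{Proof of part (a)}

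Normalize $P$ so that $\tilde v$ has mean zero over a fixed large disc. This defines $c_n$. We argue as for \eqref{E:upper}. On each compact set disjoint from $Z$, the functions $\theta_P$, $\theta_\cC$ and the local functions \eqref{E:theta} are bounded for large $n$. Near $Z$ the bound is $C\delta^{-C}$. Moreover, on any fixed disc the supremum of $v$ is bounded below.

By Montel's theorem we may pass to a subsequence along which all these functions converge. We include in this selection the unimodular constants that relate different branches. Let $\Theta$ and $\Theta^*$ be the limits of $\theta_P$ and $\theta_\cC$. They are not both identically zero. By the maximum principle, $\theta_P$ also converges near infinity and near the points of $Z\setminus\gamma$.

Consider a disc with adapted pair $\{0,j\}$. By \eqref{E:sum}, and up to a unimodular constant, $\theta_j=\theta_\cC+O(e^{-2|u|})$ there. Since $u$ is $n$ times a fixed function, the error tends to zero almost everywhere. Hence $\Theta^*$ continues analytically across $\Gamma\setminus(\gamma\cup Z)$.

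Next consider a disc that meets $\gamma$. Up to unimodular constants, on its part in $W_1$ we have
\[
\theta_1=\theta_\cC,\qquad\theta_2=\theta_P+O(e^{-2|u|}).
\]
On its part in $W_2$ the roles of $\theta_1$ and $\theta_2$ are exchanged. So $\Theta$ and $\Theta^*$ continue each other across $\gamma$.

The complement of $\gamma\cup Z$ is connected. If one of the two limits vanished identically, then so would the other, which is impossible. This proves part (a).

\subsection{Proof of part (b)}

We first show that $\Theta^*$ is analytic at each $a\in Z\setminus\gamma$. This is clear if $a\notin\Gamma$. If $a\in\Gamma$, the bound $C\delta^{-C}$ shows that $a$ is at most a pole.

In a small fixed disc $D$ around $a$, the jump of $\theta_\cC$ across $\Gamma$ has modulus $|\theta_P|e^{-2u}\le C$. The Cauchy integral of this jump over $\Gamma\cap D$ is $O(\log(1/\dist(z,\Gamma)))$, uniformly in $n$. The difference between $\theta_\cC$ and this integral is analytic in $D$. It is bounded in $L^1$ on a smaller circle transversal to $\Gamma$, and hence it is bounded near $a$. So $\Theta^*$ grows at most logarithmically along a ray that is not tangent to $\Gamma$, and there is no pole.

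We also have $\Theta^*(\infty)=0$. For bounded $\Gamma$ this holds because $\theta_\cC$ is analytic at infinity and vanishes there. For unbounded $\Gamma$ we first subtract the Cauchy integral of the jump over the tails. That integral tends to zero as $n\to\infty$, since $u\ge cn|z|^d$ on the tails.

The function $A$ in \eqref{E:A} has no jump across $\Gamma$. It is analytic in $\Omega$ except for at most simple poles at finite endpoints, as one sees by writing $\cC$ in terms of $\tilde f$. Off $\Gamma$,
\[
-A=2y\,\theta_P\theta_\cC+\theta_P\theta_\cC'-\theta_P'\theta_\cC .
\]
The same formula in terms of \eqref{E:theta} shows that $A/n$ is locally bounded in $\Omega\setminus Z$. By the maximum principle it converges to a function $A_\infty$ whose only possible singularities are simple poles at the endpoints, and
\[
(\Theta\Theta^*)^2=\frac{A_\infty^2}{4Q}\qquad\text{in }\Omega .
\]
The left side is single-valued and analytic in $\overline\CC\setminus\gamma$. It is therefore a nonzero rational function. Its poles lie on $\gamma$, and their number is at most
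\[
\sum_{a\in\gamma}\ord_aQ+2e=2\mathfrak g+2 .
\]
So it has at most $2\mathfrak g+2$ zeros. The zero of $\Theta^*$ at infinity accounts for two of them, and each zero of $\Theta$ accounts for two more. This proves part (b).

The last assertion of the theorem follows from Hurwitz's theorem, since $\theta_P$ has a zero of order $n-\deg P$ at infinity. \qed

\subsection{Proof of Corollary \ref{C:quad}}

From the definition of $T_n$,
\[
\int_\Gamma\frac{e^{-nV(t)}}{z-t}\,dt-\frac{T_n(z)}{P_n(z)}=-2\pi i\,\frac{\cC_n(z)}{P_n(z)} .
\]
Hence the quadrature error equals $-\oint_\Sigma f\,\cC_n/P_n\,dz$. Along the degrees under consideration, Hurwitz's theorem shows that no limit $\Theta$ vanishes on $\Sigma$. By Theorem \ref{T:analytic} we therefore have $|\cC_n/P_n|\le Ce^{n(2U^\mu-\ell)}$ on $\Sigma$. \qed

\section{Concluding remarks}

The only information about the $S$-curve that entered the proofs is \eqref{E:EL} and the analyticity of $Q$. In particular the results apply to the weights $e^{iz^r}$ of \cite{DH,DHK} for every $r$ and every pair of valleys, without a determination of the number of arcs.

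Some questions are not settled here. Theorem \ref{T:strong} does not compute $A$ and $E$ from $V$, and the results of \cite{DK,BT,BD} suggest that no elementary formula for them can hold uniformly. We do not know whether the number of exceptions in Theorem \ref{T:zeros}(b) can be made bounded, or whether the logarithm in part (c) is needed. Finally, for bounded contours our estimates are proved for a fixed field only. A version of Theorem \ref{T:zeros} with finite endpoints would describe Gaussian quadrature on an interval for all polynomial phases and all frequencies at once.

\begin{thebibliography}{99}

\bibitem{Apt} A.~I. Aptekarev, Sharp constants for rational approximation of analytic functions, Sb. Math. 193 (2002) 1--72.

\bibitem{AY} A.~I. Aptekarev, M.~L. Yattselev, Pad\'e approximants for functions with branch points -- strong asymptotics of Nuttall--Stahl polynomials, Acta Math. 215 (2015) 217--280.

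\bibitem{BBDY} A.~Barhoumi, P.~Bleher, A.~Dea\~no, M.~Yattselev, Investigation of the two-cut phase region in the complex cubic ensemble of random matrices, J. Math. Phys. 63 (2022) 063303.

\bibitem{Ber} M.~Bertola, Boutroux curves with external field: equilibrium measures without a variational problem, Anal. Math. Phys. 1 (2011) 167--211.

\bibitem{BM} M.~Bertola, M.~Y. Mo, Commuting difference operators, spinor bundles and the asymptotics of orthogonal polynomials with respect to varying complex weights, Adv. Math. 220 (2009) 154--218.

\bibitem{BT} M.~Bertola, A.~Tovbis, Asymptotics of orthogonal polynomials with complex varying quartic weight: global structure, critical point behavior and the first Painlev\'e equation, Constr. Approx. 41 (2015) 529--587.

\bibitem{BD} P.~Bleher, A.~Dea\~no, Painlev\'e I double scaling limit in the cubic random matrix model, Random Matrices Theory Appl. 5 (2016) 1650004.

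\bibitem{DH} A.~Dea\~no, D.~Huybrechs, Complex Gaussian quadrature of oscillatory integrals, Numer. Math. 112 (2009) 197--219.

\bibitem{DHK} A.~Dea\~no, D.~Huybrechs, A.~B.~J. Kuijlaars, Asymptotic zero distribution of complex orthogonal polynomials associated with Gaussian quadrature, J. Approx. Theory 162 (2010) 2202--2224.

\bibitem{DKMVZ} P.~Deift, T.~Kriecherbauer, K.~T.-R. McLaughlin, S.~Venakides, X.~Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, Comm. Pure Appl. Math. 52 (1999) 1335--1425.

\bibitem{DK} M.~Duits, A.~B.~J. Kuijlaars, Painlev\'e I asymptotics for orthogonal polynomials with respect to a varying quartic weight, Nonlinearity 19 (2006) 2211--2245.

\bibitem{GR} A.~A. Gonchar, E.~A. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, Math. USSR Sb. 62 (1989) 305--348.

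\bibitem{GKL} A.~Guionnet, K.~Kozlowski, A.~Little, Asymptotic expansion of the partition function for $\beta$-ensembles with complex potentials, arXiv:2411.10610.

\bibitem{HK} W.~K. Hayman, P.~B. Kennedy, Subharmonic Functions, Vol.~1, Academic Press, London, 1976.

\bibitem{HKL} D.~Huybrechs, A.~B.~J. Kuijlaars, N.~Lejon, Zero distribution of complex orthogonal polynomials with respect to exponential weights, J. Approx. Theory 184 (2014) 28--54.

\bibitem{HKL2} D.~Huybrechs, A.~B.~J. Kuijlaars, N.~Lejon, A numerical method for oscillatory integrals with coalescing saddle points, SIAM J. Numer. Anal. 57 (2019) 2707--2729.

\bibitem{KS} A.~B.~J. Kuijlaars, G.~L.~F. Silva, S-curves in polynomial external fields, J. Approx. Theory 191 (2015) 1--37.

\bibitem{MFR} A.~Mart\'inez-Finkelshtein, E.~A. Rakhmanov, Do orthogonal polynomials dream of symmetric curves?, Found. Comput. Math. 16 (2016) 1697--1736.

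\bibitem{MFRS} A.~Mart\'inez-Finkelshtein, E.~A. Rakhmanov, S.~P. Suetin, Heine, Hilbert, Pad\'e, Riemann, and Stieltjes: John Nuttall's work 25 years later, Contemp. Math. 578 (2012) 165--193.

\bibitem{MSWW} R.~Mazzeo, J.~Swoboda, H.~Weiss, F.~Witt, Ends of the moduli space of Higgs bundles, Duke Math. J. 165 (2016) 2227--2271.

\bibitem{Moc} T.~Mochizuki, Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces, J. Topol. 9 (2016) 1021--1073.

\bibitem{Nut} J.~Nuttall, Asymptotics of generalized Jacobi polynomials, Constr. Approx. 2 (1986) 59--77.

\bibitem{Olv} F.~W.~J. Olver, Asymptotics and Special Functions, Academic Press, New York, 1974.

\bibitem{Rak} E.~A. Rakhmanov, Orthogonal polynomials and $S$-curves, Contemp. Math. 578 (2012) 195--239.

\bibitem{ST} E.~B. Saff, V.~Totik, Logarithmic Potentials with External Fields, Springer, Berlin, 1997.

\bibitem{St1} H.~Stahl, Orthogonal polynomials with complex-valued weight function. I, II, Constr. Approx. 2 (1986) 225--240, 241--251.

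\bibitem{St2} H.~Stahl, Spurious poles in Pad\'e approximation, J. Comput. Appl. Math. 99 (1998) 511--527.

\end{thebibliography}

\end{document}
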